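\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Law}{\operatorname{Law}}
\newcommand{\TV}{\mathrm{TV}}

\title{\textbf{Counterexamples to the recurrence--transience dichotomy for random walk in random scenery}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We exhibit recurrent random walks on $\Z$ and $\Z^2$ whose random walk in random scenery (the generalized $T,T^{-1}$ process) is Bernoulli. This settles a question left open by den Hollander and Steif. We then prove that if a step $X_1$ satisfies $\E\log^2(1+|X_1|)<\infty$, the process is Bernoulli if and only if the walk is transient. On $\Z$, no function of smaller order can replace $\log^2$. Both results follow from two criteria, valid for arbitrary step distributions, which compare the information in the position of the walk with the size of its range.
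\end{abstract}

\tableofcontents

\section{Introduction}

Random walk in random scenery (RWRS) is a basic test case in the isomorphism theory of stationary processes. The sites of $\Z^d$ are colored independently, and a random walker reports each step that it takes, together with the color of the site that it reaches. The resulting process is also called the \textit{generalized $T,T^{-1}$ process}.

A stationary process is \textit{Bernoulli} if it is isomorphic to an i.i.d.\ process. Kalikow \cite{Ka} proved that the RWRS of simple random walk on $\Z$ is not Bernoulli, or even loosely Bernoulli, although it is a K-process \cite{Me}. His theorem has been extended to asymptotically Brownian cocycles \cite{Ru} and to smooth systems \cite{DDKN}, and refined into an isomorphism invariant \cite{Au}. These works concern walks with Gaussian scaling.

General step distributions were studied by den Hollander and Steif \cite{HS97} (see also their survey \cite{HS06}). They showed that every transient walk has a Bernoulli RWRS. They also showed that a recurrent walk does not, under two additional hypotheses: a finite moment of some positive order, and a technical condition on self-intersections. To our knowledge, the remaining question has been open since then: \emph{Is RWRS Bernoulli only when the walk is transient?} We show that the answer is no. We also show that the answer becomes yes under a second logarithmic moment, with no condition on self-intersections, and that this moment is optimal.

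Bernoulli skew products driven by a recurrent walk were known when the i.i.d.\ scenery is replaced by a system of zero entropy, such as a rotation \cite{AS} or a specially constructed mixing transformation \cite{BS}. In our examples the scenery is i.i.d., and the walk is symmetric and can be taken to have finite entropy.

Our construction uses the idea with which Malmquist and Murugan \cite[Section 5]{MM} disproved the elliptic Harnack inequality for subordinated Brownian motion. They place the jumps on widely separated scales, so that the process stays in a small region until a single jump of the next scale carries it very far away. In our setting, the long wait for that jump makes the walk recurrent and keeps its range small. The jump then lands in a box so large that every coloring of such a range appears there with nearly the right frequency. One step therefore has the effect of resampling the scenery. (That a recurrent walk can have arbitrarily heavy tails goes back to Shepp \cite{Sh}.)

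For the opposite direction, we observe the walk along a random Cantor-like set of times. Nested families of times at which the walk occupies different places are central in \cite{Ka} and \cite{Au}. We choose the times independently of the process, and replace the induction on scales by one entropy inequality. As a by-product, we obtain a short proof that Kalikow's process is not Bernoulli.

\subsection{Random walk in random scenery}

Let $\mu$ be a probability measure on $\Z^d$, $d\geq1$, whose support generates $\Z^d$ as a group. (Any walk that is not identically zero can be put in this form, by passing to the subgroup that it generates.) Let $X=(X_t)_{t\in\Z}$ be i.i.d.\ with law $\mu$. Define the walk $S$ by $S_0=0$ and $S_t-S_{t-1}=X_t$, and let $p_t(x):=\Pp(S_t=x)$ for $t\geq0$.

Let $\nu$ be a probability measure on a finite set $F$ of colors, with Shannon entropy $h>0$. The \textit{scenery} $\eta=(\eta(x))_{x\in\Z^d}$ is i.i.d.\ with law $\nu$, and independent of $X$. The RWRS is the stationary process
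\begin{equation*}
    Z_t:=(X_t,\eta(S_t)),\qquad t\in\Z.
\end{equation*}
For $J\subseteq\Z$, we write $Z_J:=(Z_t)_{t\in J}$. All time intervals are intervals of integers. The letters $c$ and $C$ denote positive constants that depend only on $\mu$.

Our criteria involve three quantities, none of which depends on the scenery:
\begin{equation*}
    R_n:=\E\,\#\{S_1,\dots,S_n\},\qquad
    H_n:=H(S_n),\qquad
    V_n:=\min\left\{|A|:\Pp(S_n\in A)\geq\tfrac12\right\}.
\end{equation*}
Here $H$ denotes Shannon entropy, with natural logarithms. Both $R_n$ and $H_n$ are non-decreasing and subadditive in $n$.

\subsection{The Bernoulli property}

We allow i.i.d.\ processes to take values in any standard Borel space, so a Bernoulli process may have infinite entropy. A Bernoulli process is in particular a \textit{factor} of an i.i.d.\ process $\zeta$: it has the law of a measurable, shift-equivariant function of $\zeta$.

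Given two laws on sequences of length $N$, let $\bar d_N$ be the infimum, over all couplings, of the expected proportion of coordinates that disagree. A finite-valued stationary process $Y$ is \textit{very weak Bernoulli} if
\begin{equation*}
    \inf_N\E\,\bar d_N\Big(\Law(Y_{[1,N]}\mid Y_{(-\infty,0]}),\Law(Y_{[1,N]})\Big)=0.
\end{equation*}
We use two theorems of Ornstein \cite{Or}. First, very weak Bernoulli processes are Bernoulli. Second, a process generated by an increasing sequence of Bernoulli factors is Bernoulli.

It follows that $Z$ is Bernoulli if, for some $\sigma$-field $\mathcal F\supseteq\sigma(Z_{(-\infty,0]})$,
\begin{equation}\label{VWB}
    \inf_N\E\,\bar d_N\Big(\Law(Z_{[1,N]}\mid\mathcal F),\Law(Z_{[1,N]})\Big)=0.
\end{equation}
Indeed, replacing each $X_t$ by $X_t\mathbf 1_{\{|X_t|\leq r\}}$ does not increase the expectation in \eqref{VWB}. By the convexity of $\bar d_N$, neither does shrinking $\mathcal F$. The truncated processes are thus very weak Bernoulli, and as $r\to\infty$ they form an increasing sequence of factors that generates $Z$.

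\subsection{Main results}

We begin with the general criteria.

\begin{theorem}\label{Criteria}
(a) If $\sup_n(\log V_n)/R_n=\infty$, then $Z$ is Bernoulli.

(b) If $S$ is recurrent and
\begin{equation}\label{Series}
    \sum_{j=0}^\infty\sqrt{H_{2^j}/R_{2^j}}<\infty,
\end{equation}
then $Z$ is not Bernoulli.

(c) If $S$ is recurrent and $(\log V_n)/R_n=O((\log n)^{-a})$ for some $a>3$, then \eqref{Series} holds.
\end{theorem}

Parts (a) and (c) classify recurrent walks by a single ratio, up to a power of $\log n$. They do not give a necessary and sufficient condition: we leave open the case where this ratio is bounded and \eqref{Series} fails. They do, however, determine exactly which logarithmic moments rule out the Bernoulli property. Recall that recurrence is only possible when $d\leq2$.

\begin{theorem}\label{Moments}
Let $d\in\{1,2\}$.

(a) Let $\Phi:[0,\infty)\to[0,\infty)$ be non-decreasing. Suppose that as $s\to\infty$, we have $\Phi(s)=o(s^2)$ if $d=1$, and $\Phi(s)=o(s\log s)$ if $d=2$. Then there is a symmetric recurrent walk on $\Z^d$, with $\E\,\Phi(\log(1+|X_1|))<\infty$, such that $Z$ is Bernoulli for every $F$ and $\nu$.

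(b) Let $S$ be a recurrent walk with $\E\log^q(1+|X_1|)<\infty$, where $q=2$ if $d=1$, and $q>1$ if $d=2$. Then $Z$ is not Bernoulli.
\end{theorem}

Together with the transient case (\cite{HS97}, or Remark \ref{Transient} below), part (b) gives the following.

\begin{corollary}
In any dimension, if $\E\log^2(1+|X_1|)<\infty$, then $Z$ is Bernoulli if and only if $S$ is transient.
\end{corollary}

The negative statements all rest on one proposition.

\begin{prop}\label{KeyProp}
Let $S$ be recurrent. Suppose there are positive integers $(n_i)_{i\geq1}$ with $n_{i+1}\geq2n_i$ and
\begin{equation}\label{TwoSums}
    \sum_{i=1}^\infty\frac{2^i}{R_{n_i}}\leq\frac14,\qquad\sum_{i=1}^\infty2^{-i}H_{n_i}<\infty.
\end{equation}
Then $Z$ is not a factor of an i.i.d.\ process.
\end{prop}

For simple random walk on $\Z$, one can take $n_i$ to be a large multiple of $8^i$. In general, we choose $n_i$ so as to balance the two sums.

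\begin{proof}[Proof of Theorem \ref{Criteria}(b)]
Let $g_j:=\sqrt{H_{2^j}R_{2^j}}$, which is finite by \eqref{Series}. Since $S$ is recurrent and not identically zero, $H_1>0$ and $R_n\to\infty$. Thus $g_j\to\infty$ and $g_j\leq g_{j+1}\leq2g_j$.

Fix $\Lambda>g_0$, and let $j(i)$ be the least $j$ with $g_j\geq\Lambda2^i$. Then $\Lambda2^i\leq g_{j(i)}<\Lambda2^{i+1}$, so $j(i)$ is strictly increasing. For $n_i:=2^{j(i)}$, we have
\begin{equation*}
    \frac{2^i}{R_{n_i}}\leq\frac1\Lambda\sqrt{\frac{H_{n_i}}{R_{n_i}}}\qquad\mbox{and}\qquad2^{-i}H_{n_i}\leq2\Lambda\sqrt{\frac{H_{n_i}}{R_{n_i}}}.
\end{equation*}
By \eqref{Series}, condition \eqref{TwoSums} holds when $\Lambda$ is large, and Proposition \ref{KeyProp} applies.
\end{proof}

Section \ref{Prelim} collects estimates for the walk alone, and proves Theorem \ref{Criteria}(c). Section \ref{FreshSection} shows when a fixed scenery looks freshly sampled, and proves Theorem \ref{Criteria}(a). Proposition \ref{KeyProp} is proved in Section \ref{KeySection}, and Theorem \ref{Moments}(b) in Section \ref{MomentSection}. The walks of Theorem \ref{Moments}(a) are built in Section \ref{ExampleSection}.

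\section{Preliminary results}\label{Prelim}

\subsection{Range and return probabilities}

Let $G_n:=\sum_{t=0}^{n-1}p_t(0)$. The next lemma is classical.

\begin{lemma}\label{Range}
We have $n\leq G_nR_n\leq2n$. In particular, $R_n/n\to0$ if $S$ is recurrent. Moreover, $\sum_{t\in J}p_t(0)\leq G_n$ for every interval $J$ of at most $n$ non-negative integers.
\end{lemma}

\begin{proof}
Let $\gamma_t:=\Pp(S_1\neq0,\dots,S_t\neq0)$, with $\gamma_0=1$. Counting each site at its last visit gives $R_n=\sum_{t=0}^{n-1}\gamma_t$. Decomposing at the last zero up to time $m$ gives $\sum_{s+t=m}p_s(0)\gamma_t=1$. Summing over $m<n$ gives $n\leq G_nR_n$, and summing over $m<2n$ gives $G_nR_n\leq2n$. The last claim follows from the Markov property at the first zero in $J$.
\end{proof}

Part (a) of the following lemma is also standard. Part (b) says that rare long jumps make a walk on $\Z$ behave like a planar walk for a long time.

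\begin{lemma}\label{Returns}
Let $S$ be recurrent.

(a) For $t\geq1$, $p_t(0)\leq Ct^{-d/2}$. Hence $d\leq2$, $G_n\leq C\sqrt n$, and $R_n\geq c\sqrt n$.

(b) Let $d=1$. If $A$ is sufficiently large (depending on $\mu$) and $\theta:=\Pp(|X_1|>A)>0$, then
\begin{equation*}
    G_n\leq1+C\sqrt n\left((n\theta)^{-1/4}+\frac1{A\sqrt\theta}\right)\qquad\mbox{for all $n\geq1$}.
\end{equation*}
\end{lemma}

\begin{proof}
Let $\varphi$ be the characteristic function of $\mu$, and let $\langle\cdot\rangle$ denote the average over $s\in[0,2\pi)^d$. Since $|\varphi|\leq\exp(-(1-|\varphi|^2)/2)$, Fourier inversion gives
\begin{equation}\label{Fourier}
    p_t(0)\leq\left\langle e^{-t\psi(s)/2}\right\rangle,\qquad\psi(s):=1-|\varphi(s)|^2=\E\left[1-\cos(s\cdot(X_1-X_2))\right].
\end{equation}
For $\lambda>0$, the function $f_\lambda(u):=e^{-\lambda(1-\cos u)}$ has average at most $C\lambda^{-1/2}$ over a period.

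(a) The support of $\mu$ lies in no hyperplane through $0$, because it generates $\Z^d$. It lies in no other affine hyperplane, because $S$ is recurrent. Therefore, $X_1-X_2$ has linearly independent atoms $v_1,\dots,v_d$, and $e^{-t\psi(s)/2}\leq\prod_if_{ct}(s\cdot v_i)$. The map $s\mapsto(s\cdot v_i)_i$ is a surjective endomorphism of the torus, so it preserves Haar measure. This gives the bound on $p_t(0)$. The other claims follow by summation and Lemma \ref{Range}.

(b) Fix an atom $x_0$ of $\mu$, and suppose $A\geq2|x_0|+1$. Let $Y$ have the law of $X_1-x_0$ given $|X_1|>A$, so $|Y|\geq A/2$. We have both
\begin{equation*}
    \psi(s)\geq c(1-\cos v_1s)\qquad\mbox{and}\qquad\psi(s)\geq\mu(x_0)\,\theta\,\E[1-\cos Ys].
\end{equation*}
Averaging these bounds and applying Jensen's inequality in \eqref{Fourier},
\begin{equation*}
    p_t(0)\leq\E\left\langle f_{ct}(v_1s)\,f_{ct\theta}(Ys)\right\rangle.
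\end{equation*}
Given $Y$, cut $[0,2\pi)$ into $|Y|$ equal arcs. Each arc is a period of the second factor. On each arc, the first factor is at most its average plus its variation there, and its total variation is at most $2|v_1|$. Thus,
\begin{equation*}
    p_t(0)\leq\frac C{\sqrt{t\theta}}\left(\frac1{\sqrt t}+\frac1A\right).
\end{equation*}
By (a) and the inequality $\min\{1,x+y\}\leq\sqrt x+y$, it follows that $\sqrt t\,p_t(0)\leq C(t\theta)^{-1/4}+C/(A\sqrt\theta)$. Now divide by $\sqrt t$ and sum over $1\leq t<n$.
\end{proof}

\subsection{A lemma concerning small atoms}

\begin{lemma}\label{Split}
Let $\lambda>0$ and $\delta:=\Pp(p_n(S_n)\leq\lambda)$. For every integer $K\geq1$, we can write $p_{Kn}=u+v$, where $u,v\geq0$, $\sum_xu(x)=(1-\delta)^K$, and $\max_xv(x)\leq K\lambda$.
\end{lemma}

\begin{proof}
Let $p'':=p_n\mathbf 1_{\{p_n\leq\lambda\}}$ and $p':=p_n-p''$. Take $u:=(p')^{*K}$ and $v:=\sum_{i=0}^{K-1}(p')^{*i}*p''*p_n^{*(K-1-i)}$.
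\end{proof}

As a first application, we bound $H_n$ in terms of the numbers $V_m$.

\begin{proof}[Proof of Theorem \ref{Criteria}(c)]
Fix $n\geq2$. Let $L:=-\log p_n(S_n)$ and $b_l:=\log(2^{l+2}V_{2^ln})$ for $l\geq0$. Apply Lemma \ref{Split} with $K=2^l$ and $\lambda=e^{-b_l}$, and sum over a set that attains $V_{Kn}$. This gives $\frac12\leq(1-\delta)^K+\frac14$, so
\begin{equation*}
    \Pp(L\geq b_l)=\delta\leq2^{-l}\log4\leq2^{1-l}.
\end{equation*}
Since $b_l\to\infty$, either $L\leq b_0$ or $b_l<L\leq b_{l+1}$ for some $l$. Hence
\begin{equation*}
    H_n=\E L\leq b_0+\sum_{l\geq0}2^{1-l}b_{l+1}\leq C+4\sum_{l\geq0}2^{-l}\log V_{2^ln}.
\end{equation*}
By hypothesis and subadditivity, $\log V_{2^ln}\leq C2^lR_n(\log(2^ln))^{-a}$. Using $R_n\geq c\sqrt n$, we obtain $H_n/R_n=O(n^{-1/2}+(\log n)^{1-a})$. Since $a>3$, this implies \eqref{Series}.
\end{proof}

\section{The ``fresh scenery'' lemma}\label{FreshSection}

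Suppose that we know the whole scenery, but that the position of the walker is spread over far more sites than there are ways to color the next piece of its path. Then our knowledge is of almost no use in predicting what the walker will see. The following lemma makes this precise. It is a second moment version of the soft covering argument from information theory (see \cite{Wy}).

\begin{lemma}\label{Fresh}
Let $n,K\geq1$ be integers, and let $J:=[Kn+1,Kn+K^2n]$. Then
\begin{equation}\label{FreshBound}
    \E\left\|\Law(Z_J\mid\eta)-\Law(Z_J)\right\|_{\TV}\leq\frac1K+2^{-K}+(2|F|)^{K^3R_n}\sqrt{K/V_n}.
\end{equation}
\end{lemma}

\begin{proof}
The set $\{x:p_n(x)>1/V_n\}$ has fewer than $V_n$ elements, so its probability is less than $1/2$. By Lemma \ref{Split}, $p_{Kn}=u+v$, where $u$ has total mass $|u|\leq2^{-K}$ and $\max v\leq K/V_n$. Write $|v|=1-|u|$.

The steps $X_J$, the position $S_{Kn}$, and the scenery are independent. Condition on $X_J$. This fixes the set $D:=\{S_t-S_{Kn}:t\in J\}$, and $Z_J$ becomes a function of the pattern $(\eta(S_{Kn}+y))_{y\in D}$. This pattern has law $\nu^D$. Given $\eta$, it has law $Q_u+Q_v$, where
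\begin{equation*}
    Q_v(\pi):=\sum_xv(x)\,\mathbf 1_{\{\eta(x+y)=\pi(y)\text{ for all }y\in D\}},\qquad\pi\in F^D,
\end{equation*}
and $Q_u$ is defined in the same way.

The mean of $Q_v(\pi)$ is $|v|\,\nu^D(\pi)$. The indicators for $x$ and $x'$ are independent unless $x-x'\in D-D$. Therefore,
\begin{equation*}
    \operatorname{Var}Q_v(\pi)\leq\sum_xv(x)\sum_{x'\in x+D-D}v(x')\leq|D|^2K/V_n.
\end{equation*}
The measures $Q_u$ and $|u|\,\nu^D$ both have mass $|u|$. Summing over $\pi$ and using the Cauchy--Schwarz inequality, we find that given $X_J$,
\begin{equation*}
    \E\left\|Q_u+Q_v-\nu^D\right\|_{\TV}\leq2^{-K}+|F|^{|D|}|D|\sqrt{K/V_n}\leq2^{-K}+(2|F|)^{|D|}\sqrt{K/V_n}.
\end{equation*}
Finally, $\E|D|=R_{K^2n}\leq K^2R_n$, so $\Pp(|D|>K^3R_n)\leq1/K$. Averaging over $X_J$ gives \eqref{FreshBound}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Criteria}(a)]
Let $\mathcal F:=\sigma(\eta,X_{(-\infty,0]})$. This contains the past of $Z$, and $\Law(Z_{[1,N]}\mid\mathcal F)=\Law(Z_{[1,N]}\mid\eta)$.

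Fix $K$. Since $R_n\geq1$ and $(\log V_n)/R_n$ is unbounded, we can choose $n$ so that the right-hand side of \eqref{FreshBound} is at most $3/K$. Let $N:=Kn+K^2n$. Couple the two laws in \eqref{VWB} maximally on $J$, and extend the coupling arbitrarily to the first $Kn$ coordinates. These make up a proportion less than $1/K$ of all coordinates, so the expectation in \eqref{VWB} is at most $4/K$. Since $K$ was arbitrary, $Z$ is Bernoulli.
\end{proof}

\begin{remark}\label{Transient}
A transient walk sees fresh scenery for a different reason, and we include this known argument for completeness. Let $\mathcal F:=\sigma(Z_{(-\infty,0]})$, and obtain $\eta'$ from $\eta$ by resampling the colors on $\{S_s:s\leq0\}$. Then $(X_t,\eta'(S_t))_{t\geq1}$ is a copy of $(Z_t)_{t\geq1}$ that is independent of $\mathcal F$. The two differ at time $t$ with probability at most $\sum_{s\geq t}p_s(0)$. This tends to $0$ by transience, so \eqref{VWB} holds.
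\end{remark}

\section{Proof of Proposition \ref{KeyProp}}\label{KeySection}

Throughout this section, we assume the hypotheses of Proposition \ref{KeyProp}. In particular, $H_1<\infty$. For a discrete random variable $Y$ of finite entropy, let $I(Y;\eta):=H(Y)-H(Y\mid\eta)$ be its mutual information with the scenery.

We will record the position and the color at $2^k$ random times. By the first sum in \eqref{TwoSums}, the positions are mostly distinct, so the record carries information of order $2^k$ about $\eta$. Suppose that $Z$ is a factor of an i.i.d.\ process. By the second sum, the record can then be almost recovered from the i.i.d.\ variables near the chosen times. By recurrence, those variables carry information only $o(2^k)$ about $\eta$.

\subsection{Two facts about information}

Let $t_1,\dots,t_m\geq1$ be deterministic times, let $P:=(S_{t_i})_{i\leq m}$, and let $\Gamma:=(S_{t_i},\eta(S_{t_i}))_{i\leq m}$. Since $P$ is independent of $\eta$, we have $H(\Gamma\mid\eta)=H(P)$. Given $P$, the colors at the distinct sites are i.i.d. Therefore,
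\begin{equation}\label{InfoIdentity}
    I(\Gamma;\eta)=H(\Gamma)-H(P)=h\,\E\,\#\{S_{t_1},\dots,S_{t_m}\}.
\end{equation}
In particular, $I(Z_{[1,M]};\eta)=hR_M$.

The next lemma is a form of Shearer's inequality. Galicza and Pete \cite{GP} used an inequality of this kind to rule out reconstruction from sparse subsets of i.i.d.\ variables.

\begin{lemma}\label{Shearer}
Let $B$ be a finite interval, and let $(\xi_s)_{s\in B}$ be independent finite-valued random variables, on the same probability space as $\eta$. Let $W$ be a random subset of $B$ with $\Pp(s\in W)\leq\beta$ for all $s$. Then
\begin{equation*}
    \sum_{w\subseteq B}\Pp(W=w)\,I(\xi_w;\eta)\leq\beta\,I(\xi_B;\eta).
\end{equation*}
\end{lemma}

\begin{proof}
Let $a_s:=H(\xi_s)-H(\xi_s\mid\eta,(\xi_t)_{t<s})\geq0$. By independence and the chain rule, $\sum_{s\in B}a_s=I(\xi_B;\eta)$. Since conditioning reduces entropy, the same calculation gives $I(\xi_w;\eta)\leq\sum_{s\in w}a_s$ for every $w\subseteq B$. Now average over $w$.
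\end{proof}

\subsection{A random set of times}

Fix $k\geq1$, and let $N:=n_1+\dots+n_k\leq2n_k$. Let $U_0$ be uniform on $[1,N]$, and let $U_i$ be uniform on $[1,n_i]$ for $1\leq i\leq k$. We take these to be independent of each other and of everything else. Let
\begin{equation*}
    t(\omega):=U_0+\sum_{i=1}^k\omega_iU_i\in[1,2N],\qquad\omega\in\{0,1\}^k.
\end{equation*}

\begin{lemma}\label{Distinct}
We have $\E\,\#\{S_{t(\omega)}:\omega\in\{0,1\}^k\}\geq2^{k-1}$.
\end{lemma}

\begin{proof}
Let $\omega\neq\omega'$, and let $i$ be the largest index at which they differ. Given $(U_j)_{j\neq i}$, the difference $t(\omega)-t(\omega')$ is uniform on an interval of $n_i$ integers. Applying Lemma \ref{Range} to the negative and non-negative parts of this interval,
\begin{equation*}
    \Pp\left(S_{t(\omega)}=S_{t(\omega')}\right)=\E\left[p_{|t(\omega)-t(\omega')|}(0)\right]\leq\frac{2G_{n_i}}{n_i}\leq\frac4{R_{n_i}}.
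\end{equation*}
For given $\omega$ and $i$, there are $2^{i-1}$ such $\omega'$. By \eqref{TwoSums}, the probability that $\omega$ shares its site with some $\omega'\neq\omega$ is at most $1/2$. Summing over $\omega$ proves the lemma.
\end{proof}

\subsection{An upper bound on the information in the record}

\begin{proof}[Proof of Proposition \ref{KeyProp}]
Suppose that a copy $\tilde Z$ of $Z$ is a shift-equivariant function of an i.i.d.\ process $\zeta$. Choose finite-valued functions $\kappa_r$ on the state space of $\zeta$, whose partitions increase with $r$ and generate the Borel $\sigma$-field. Since $H(\tilde Z_0)\leq H_1+h<\infty$, the martingale convergence theorem for entropy gives
\begin{equation*}
    \varepsilon_r:=H\big(\tilde Z_0\mid\kappa_r(\zeta_{-r}),\dots,\kappa_r(\zeta_r)\big)\to0\qquad\mbox{as $r\to\infty$}.
\end{equation*}
Fix integers $r\geq1$ and $k>i_0\geq1$. Let $\ell:=n_{i_0}$ and $\xi_s:=\kappa_r(\zeta_s)$. Let $N$, $U=(U_0,\dots,U_k)$, and $t(\omega)$ be as above.

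We first put $\zeta$ on the same probability space as $(X,\eta)$. Sample $(X,\eta)$, and if $Z_{[1,3N]}=z$, sample $\zeta$ from its conditional law given $\tilde Z_{[1,3N]}=z$. Then $\zeta$ is still i.i.d., $\tilde Z_{[1,3N]}=Z_{[1,3N]}$, and $\zeta$ is conditionally independent of $\eta$ given $Z_{[1,3N]}$. Let $B:=[1-r,3N+r]$. By the data processing inequality and \eqref{InfoIdentity},
\begin{equation}\label{TotalInfo}
    I(\xi_B;\eta)\leq I(Z_{[1,3N]};\eta)=hR_{3N}.
\end{equation}

Now fix the value of $U$, and let
\begin{equation*}
    \Gamma:=\big(S_{t(\omega)},\eta(S_{t(\omega)})\big)_{\omega\in\{0,1\}^k},\qquad
    J:=\bigcup_\omega[t(\omega),t(\omega)+\ell],\qquad
    W:=J+[-r,r].
\end{equation*}
Note that $J\subseteq[1,3N]$ and $W\subseteq B$. For $\omega\neq0$, let $i(\omega)$ be the \emph{smallest} index $i$ with $\omega_i=1$, and obtain $\omega^-$ from $\omega$ by setting this coordinate to $0$. Then
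\begin{equation*}
    D_\omega:=S_{t(\omega)}-S_{t(\omega^-)}
\end{equation*}
is the sum of the $U_{i(\omega)}$ steps that follow time $t(\omega^-)$. Hence $H(D_\omega)\leq H_{n_{i(\omega)}}$. If $i(\omega)\leq i_0$, then $D_\omega$ is a function of $Z_J$.

Every $S_{t(\omega)}$ equals $S_{U_0}$ plus a sum of such increments, and every color in $\Gamma$ can be read from $Z_J$. Thus, $\Gamma$ is determined by three things:
\begin{itemize}
    \item The variables $Z_J$. By stationarity, $H(Z_J\mid\xi_W)\leq|J|\,\varepsilon_r\leq2^k(\ell+1)\varepsilon_r$.
    \item The position $S_{U_0}$, whose entropy is at most $H_N\leq2H_{n_k}$.
    \item The increments $D_\omega$ with $i(\omega)>i_0$. There are $2^{k-i}$ of them with $i(\omega)=i$.
\end{itemize}
Since $I(\Gamma;\eta)\leq I(\xi_W;\eta)+H(\Gamma\mid\xi_W)$, we obtain, for every value of $U$,
\begin{equation}\label{Upper}
    I(\Gamma;\eta)\leq I(\xi_W;\eta)+2^k(\ell+1)\varepsilon_r+2H_{n_k}+2^k\sum_{i>i_0}2^{-i}H_{n_i}.
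\end{equation}

We now average \eqref{Upper} over $U$. By \eqref{InfoIdentity} and Lemma \ref{Distinct}, the average of the left-hand side is at least $h2^{k-1}$. Because of the term $U_0$, each $t(\omega)$ takes any given value with probability at most $1/N$. Hence $\Pp(s\in W)\leq2^k(\ell+2r+1)/N$ for all $s$. Applying Lemma \ref{Shearer} and \eqref{TotalInfo}, and dividing by $2^k$,
\begin{equation*}
    \frac h2\leq(\ell+2r+1)\frac{hR_{3N}}N+2^{1-k}H_{n_k}+(\ell+1)\varepsilon_r+\sum_{i>i_0}2^{-i}H_{n_i}.
\end{equation*}
As $k\to\infty$, the first term tends to $0$ by recurrence, and the second by \eqref{TwoSums}. Letting $r\to\infty$ next removes the third term, and letting $i_0\to\infty$ last removes the fourth. This contradicts $h>0$.
\end{proof}

\section{Walks with logarithmic moments}\label{MomentSection}

In this section we prove Theorem \ref{Moments}(b), by verifying \eqref{Series}. Let $\Delta_t:=\log(1+|X_t|)$ and $\rho_n:=H_n/R_n$. By Lemma \ref{Range}, $\rho_n\leq H_nG_n/n$.

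Gibbs' inequality, with a reference law proportional to $(1+|x|)^{-d-1}$, gives $H_n\leq C+(d+1)\E\log(1+|S_n|)$. Therefore,
\begin{equation}\label{EntropyMax}
    H_n\leq C\left(1+\log n+\E\max_{1\leq t\leq n}\Delta_t\right).
\end{equation}
The last expectation is at most $(n\,\E\Delta_1^q)^{1/q}$, so $H_n=O(n^{1/q})$.

\begin{proof}[Proof of Theorem \ref{Moments}(b)]
If $d=2$, then $G_n\leq C\log(2n)$ by Lemma \ref{Returns}(a). Thus $\rho_n=O(n^{1/q-1}\log n)$, and \eqref{Series} holds.

Now let $d=1$ and $q=2$. The bounds $H_n\leq C\sqrt n$ and $G_n\leq C\sqrt n$ only give $\rho_n\leq C$. We will show that a large value of $\rho_n$ requires very long jumps, and that these jumps make $\rho$ small at all much later times.

Let $\delta>0$ be small, and suppose that $\rho_n\geq\delta$ for some $n\geq\delta^{-10}$. Let
\begin{equation*}
    A:=\exp(n^{1/4})-1,\qquad\theta:=\Pp(|X_1|>A)=\Pp(\Delta_1>n^{1/4}).
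\end{equation*}
By the Cauchy--Schwarz inequality,
\begin{equation*}
    \E\max_{1\leq t\leq n}\Delta_t\leq n^{1/4}+n\,\E\left[\Delta_1\mathbf 1_{\{\Delta_1>n^{1/4}\}}\right]\leq n^{1/4}+Cn\sqrt\theta.
\end{equation*}
By \eqref{EntropyMax}, $\delta\leq CH_n/\sqrt n\leq C\delta^{5/2}+C\sqrt{n\theta}$. For small $\delta$, this forces $n\theta\geq c\delta^2$. Since $A\geq cn^{3/2}$, we also have $A\sqrt\theta\geq c\delta n\geq c\delta^{-9}$. For every $m\geq\delta^{-10}n$, we have $m\theta\geq c\delta^{-8}$, so Lemma \ref{Returns}(b) gives
\begin{equation*}
    \rho_m\leq\frac{CG_m}{\sqrt m}\leq C\left(m^{-1/2}+(m\theta)^{-1/4}+\frac1{A\sqrt\theta}\right)\leq C\delta^2<\delta.
\end{equation*}

Take $n$ to be minimal, if it exists. We conclude that the set $\{m:\rho_m\geq\delta\}$ is covered by $[1,\delta^{-10})$ and at most one interval of the form $[n,\delta^{-10}n)$. With $\delta=2^{-r}$, this shows that for all large $r$,
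\begin{equation*}
    \#\{j:\rho_{2^j}\geq2^{-r}\}\leq20r+2.
\end{equation*}
Since $\sum_r(20r+2)2^{-(r-1)/2}<\infty$, \eqref{Series} holds. In both dimensions, Theorem \ref{Criteria}(b) completes the proof.
\end{proof}

\section{Specific counterexamples}\label{ExampleSection}

It remains to produce recurrent walks to which Theorem \ref{Criteria}(a) applies. We write $a_m\ll b_m$ if $a_m/b_m\to0$.

\subsection{A general recipe for recurrent walks with Bernoulli RWRS}

The following construction is modeled on \cite[Theorem 5.1 and Corollary 5.2]{MM}, with uniform distributions on boxes in place of Gaussians.

Let $d\in\{1,2\}$. Let $(A_m)_{m\geq0}$ and $(T_m)_{m\geq0}$ be increasing sequences of positive integers, with $T_0\geq4$ and $T_{m+1}\geq2T_m$. Let
\begin{equation}\label{Mixture}
    \mu:=\sum_{m=0}^\infty w_m\operatorname{Unif}\left(\{-A_m,\dots,A_m\}^d\right),\qquad w_{m+1}:=\frac1{T_m},\qquad w_0:=1-\sum_{m=0}^\infty\frac1{T_m}.
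\end{equation}
Thus each step first picks a \textit{level} $m$ with probability $w_m$, and then picks a point of the corresponding box. The mean waiting time for a step of level $m+1$ is $T_m$. The measure $\mu$ is symmetric and has full support.

\begin{theorem}\label{Recipe}
Let $B_m:=A_m\sqrt{T_m}$ if $d=1$, and $B_m:=A_m^2T_m/\log T_m$ if $d=2$. If
\begin{equation}\label{RecipeCondition}
    B_m\ll\min\{T_m,\log A_{m+1}\},
\end{equation}
then the walk with step distribution \eqref{Mixture} is recurrent, and $Z$ is Bernoulli for every $F$ and $\nu$.
\end{theorem}

\begin{proof}
We first consider the walk before it takes a step of level greater than $m$. Let $1\leq t\leq T_m/8$. Since $\sum_{l>m}w_l\leq2/T_m$, such a step occurs by time $t$ with probability at most $1/4$. The sum of the other steps up to time $t$ has second moment at most $dA_m^2t$. By Chebyshev's inequality,
\begin{equation*}
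    \Pp\left(|S_t|\leq2A_m\sqrt{dt}\right)\geq\frac12.
\end{equation*}
This ball contains at most $CA_m^dt^{d/2}$ lattice points. By symmetry and the Cauchy--Schwarz inequality,
\begin{equation*}
    p_{2t}(0)=\sum_xp_t(x)^2\geq cA_m^{-d}t^{-d/2}.
\end{equation*}
Summing over $t$ gives $G_{T_m}\geq cT_m/B_m$ for large $m$. This tends to infinity by \eqref{RecipeCondition}, so $S$ is recurrent. By Lemma \ref{Range}, we also have
\begin{equation}\label{SmallRange}
    R_{2T_m}\leq2R_{T_m}\leq CB_m.
\end{equation}

Next, we consider the effect of one long step. The probability that none of the first $2T_m$ steps has level $m+1$ is at most $e^{-2}<1/4$. Given the levels, if one of them is $m+1$, then $S_{2T_m}$ takes each value with probability at most $1/A_{m+1}$. Hence $\frac12\leq\frac14+V_{2T_m}/A_{m+1}$, that is,
\begin{equation}\label{LargeSpread}
    V_{2T_m}\geq A_{m+1}/4.
\end{equation}
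By \eqref{RecipeCondition}, \eqref{SmallRange}, and \eqref{LargeSpread}, $(\log V_{2T_m})/R_{2T_m}\to\infty$. Theorem \ref{Criteria}(a) now shows that $Z$ is Bernoulli.
\end{proof}

\subsection{An explicit counterexample with finite entropy}

\begin{example}
Let $d=1$, $A_0=2$, $A_{m+1}=2^{A_m^5}$, and $T_m=A_m^6$. Then \eqref{Mixture} is symmetric and unimodal, and has finite entropy. The walk is recurrent, and $Z$ is isomorphic to its own step sequence $X$.
\end{example}

\begin{proof}
A mixture of uniform laws on centered intervals is symmetric and unimodal. We have $B_m=A_m^4$, so \eqref{RecipeCondition} holds. Thus $S$ is recurrent and $Z$ is Bernoulli. Moreover,
\begin{equation*}
    \E\log(1+|X_1|)\leq C+C\sum_mA_m^5/A_m^6<\infty,
\end{equation*}
so $H_1<\infty$ by \eqref{EntropyMax}. The entropy of $Z$ is $\lim_n(nH_1+hR_n)/n=H_1$, which is the entropy of $X$. Bernoulli processes of equal entropy are isomorphic \cite{Or}.
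\end{proof}

\subsection{Counterexamples with prescribed moments}

\begin{proof}[Proof of Theorem \ref{Moments}(a)]
Let $A_0:=1$. Suppose that $A_m$ and all $T_l$ with $l<m$ have been chosen. For a large integer $T$, let $B(T)$ be the value that $B_m$ takes when $T_m=T$, and let
\begin{equation*}
    A(T):=\left\lceil e^{(m+1)B(T)}\right\rceil,\qquad s(T):=\log\left(1+\sqrt d\,A(T)\right).
\end{equation*}
As $T\to\infty$ with $m$ fixed, $s(T)\sim(m+1)B(T)$. Therefore,
\begin{equation*}
    s(T)^2\sim(m+1)^2A_m^2T\quad\mbox{if $d=1$},\qquad s(T)\log s(T)\sim(m+1)A_m^2T\quad\mbox{if $d=2$}.
\end{equation*}
In either case, the hypothesis on $\Phi$ gives $\Phi(s(T))/T\to0$. We also have $B(T)/T\to0$ and $A(T)\to\infty$. Hence we can choose $T_m\geq4$, with $T_m\geq2T_{m-1}$ if $m\geq1$, such that
\begin{equation*}
    \frac{\Phi(s(T_m))}{T_m}\leq2^{-m},\qquad\frac{B(T_m)}{T_m}\leq2^{-m},\qquad A_{m+1}:=A(T_m)>A_m.
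\end{equation*}
Since $\log A_{m+1}\geq(m+1)B_m$, the resulting sequences satisfy \eqref{RecipeCondition}. By Theorem \ref{Recipe}, the walk is recurrent and $Z$ is Bernoulli for every $F$ and $\nu$. Finally,
\begin{equation*}
    \E\,\Phi(\log(1+|X_1|))\leq\Phi\left(\log(1+\sqrt d)\right)+\sum_{m=0}^\infty\frac{\Phi(s(T_m))}{T_m}<\infty.\qedhere
\end{equation*}
\end{proof}

\end{document}
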